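\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbE}{\mathbb E}
\newcommand{\mbL}{\mathbb L}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcK}{\mathcal K}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcN}{\mathcal N}
\newcommand{\hX}{\widehat X}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\mathrm{ext}}
\def\d{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
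\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Open Hodge integrals in all genera and the open-closed correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we construct, in all genera, the integrals of psi-classes with the Euler class of the real Hodge bundle over the moduli space of graded Riemann surfaces with one boundary component. We prove that, up to an explicit factor, they equal the intersection numbers of the extended $2$-spin theory on the moduli space of closed curves. This was conjectured by Buryak and Rossi. The proof is a cobordism between the two moduli problems, so it also explains geometrically the genus $0$ open-closed correspondence of Buryak, Clader and Tessler for $r=2$. As a consequence, the open Hodge integrals are determined by the discrete KdV equation, and they satisfy an analogue of the $\lambda_g$ formula with Euler numbers in place of Bernoulli numbers.
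\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

The intersection theory on the moduli space of Riemann surfaces with boundary was founded by Pandharipande, Solomon and Tessler~\cite{PST24} in the case of disks, and was extended to all genera by Solomon and Tessler, see~\cite{Tes23}. These moduli spaces themselves have boundary, so an integral of psi-classes has to be defined as an Euler number relative to suitable boundary conditions. The resulting numbers satisfy the open KdV equations~\cite{BT17}, and their refinement by the number of boundary components is described by the Kontsevich-Penner matrix model~\cite{ABT17,Wan25}.

\medskip

Buryak, Clader and Tessler~\cite{BCT19,BCT24} discovered that the intersection numbers of disks are also intersection numbers on the moduli space of \emph{closed} curves of genus $0$, namely those of the extended $r$-spin theory. They proved this open-closed correspondence by comparing recursions on the two sides, which leaves its geometric origin unexplained.

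\medskip

Buryak and Rossi~\cite{BR21} constructed the extended $r$-spin classes in all genera and solved the theory for $r=2$ in terms of the discrete KdV hierarchy. They showed that the most direct higher genus version of the correspondence, with psi-classes alone on the open side, is impossible. Instead they conjectured~\cite[Conjecture~6.1]{BR21} that Hodge integrals can be constructed geometrically on the moduli space of surfaces with one boundary component, and that these are the numbers computed by the extended $2$-spin theory. As far as we know, no such construction has been given. The theories of~\cite{Tes23,TZ26} in positive genus involve only the cotangent lines and Witten's bundle.

\medskip

We prove this conjecture in all genera. The integrand is the Euler class of the bundle of holomorphic differentials that are real along the boundary, and the boundary conditions follow the forgetful rule of~\cite{PST24}. The dimension argument that makes psi-integrals well defined is not sufficient here, because part of the Hodge bundle is lost when a nonseparating node is normalized. We show that a generic homotopy of boundary conditions can vanish only on surfaces whose dual graph is a single cycle, and that these contribute nothing (Theorem~\ref{theorem:definition}).

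\medskip

We then identify the open Hodge integrals with the extended $2$-spin numbers (Theorem~\ref{theorem:main}). For this we replace the boundary marked points by internal Ramond points. The new moduli space contains the open theory as a corner, where all Ramond points reach the boundary of the surface. It contains the closed theory as a face, where the boundary shrinks to a point. The two contributions agree because of a section without zeros, which is built from a spinor $\xi$ with positive imaginary part along the boundary. At a zero of this section the form $\Im\xi^2$ would be the differential of a function with no minimum. The Hodge bundle is the obstruction to the exactness of this form, and this is the reason for its presence in the correspondence.

\medskip

Several ingredients come from earlier work. Sign conditions on disks with one Ramond point and at a contracted boundary are used in genus $0$ in~\cite{BCT24}. The antilinear deformation of $\bar\d$ that we use is a form of Witten's equation~\cite{Wit93}; for its relation to the parity of a spin structure see~\cite{LP12}. The use of the maximum principle for differentials with real periods on degenerating curves goes back to Grushevsky and Krichever~\cite{GK09}, see also~\cite{GKN19}.

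\medskip

Finally, we combine the correspondence with the results of~\cite{BR21} and obtain one equation that determines all the open Hodge integrals (Theorem~\ref{theorem:discrete KdV}). It gives closed formulas when there is one boundary point or one internal point. The first of them is an open analogue of the $\lambda_g$ formula of Faber and Pandharipande~\cite{FP03}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Graded surfaces and coherent families}

In Section~\ref{subsection:graded} we recall the moduli space of graded surfaces. In Section~\ref{subsection:coherent} we describe the boundary conditions and construct the auxiliary data used later. Throughout the paper $i=\sqrt{-1}$ and $[n]:=\{1,\ldots,n\}$.

\subsection{Moduli space of graded surfaces: overview}\label{subsection:graded}

A \emph{stable surface} $\Sigma$ is a half of a connected stable curve with an antiholomorphic involution that has fixed points. This curve is called the \emph{double}, and its arithmetic genus $G$ is called the genus of $\Sigma$. A real node of the double is either a \emph{boundary node} or a \emph{contracted boundary}, which is a boundary circle shrunk to a point. The other nodes are \emph{internal}. An irreducible component of $\Sigma$ is \emph{closed} if it has no boundary circles.

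Our surfaces carry boundary marked points, ordinary internal marked points $z_j$, $j\in J$, and \emph{Ramond} internal marked points $w_a$, $a\in I$. A \emph{grading} consists of the following data.
\begin{itemize}
\item A spin bundle $S$ on the double, $S^{\otimes 2}\cong\omega(\sum_a(w_a+\bar w_a))$, with a compatible lift of the involution, such that the squares of real sections are nonnegative along the oriented boundary. As usual, $S$ is an orbifold bundle at the nodes. The square of a section can have a pole at a \emph{Ramond} node, and has none at a \emph{Neveu-Schwarz} node.
\item A \emph{lifting}, that is, an orientation of the real part of $S$ over the complement of the special points in $\d\Sigma$. A point is \emph{legal} if the lifting changes sign there, and \emph{illegal} otherwise. All boundary marked points are legal. Every boundary node is Neveu-Schwarz and has one legal and one illegal half-node.
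\item A \emph{framing} at each $w_a$ and at each contracted boundary, which is required to be Ramond. This is a vector $e$ in the fiber of $S$ with $\res e^2=\frac{i}{2\pi}$.
\end{itemize}
At a framed point $w$ we regard the value $\xi(w)$ of a section of $S$ as a complex number.

We use the following facts, see~\cite[Section~2]{Tes23} and~\cite[Section~2]{TZ23}. In the second reference our points $w_a$ are called normalized contracted boundary marked points.
\begin{itemize}
\item Graded surfaces of genus $G$ with $k'$ boundary marked points form a compact orbifold with corners of dimension $3G-3+k'+2|I|+2|J|$, with a universal graded surface. It is empty unless
\begin{gather}\label{eq:parity}
G+k'+|I|\ \text{ is odd}.
\end{gather}
\item Each boundary node and each contracted boundary contributes $1$ to the codimension of a stratum, and each internal node contributes $2$.
\item Normalizing a boundary node, and forgetting an illegal point with subsequent stabilization, define smooth maps of moduli spaces, covered by maps of universal surfaces.
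\end{itemize}
We call $T=(G,k',I,J)$ the \emph{type}. We denote by $\oM_T$ the moduli space with unordered boundary points, and by $\oM'_T\subset\oM_T$ the open set of surfaces without boundary nodes.

Let $\mbL_j$ be the cotangent line at $z_j$. The \emph{real Hodge bundle} $\mbE_\mbR$ is the bundle of real sections of the dualizing sheaf of the double. It has real rank $G$. For a smooth surface, the map $\alpha\mapsto[\Re\alpha]$ is an isomorphism $\mbE_\mbR\cong H^1(\Sigma,\mbR)$.

\subsection{Coherent families}\label{subsection:coherent}

Until the end of Section~\ref{section:correspondence} we fix nonnegative integers $g,k,l$ and $d_1,\ldots,d_l$ with
\begin{gather}\label{eq:dimension}
2\sum_{j=1}^l d_j=4g-3+k+2l.
\end{gather}
In particular, $k$ is odd. We consider only the finitely many types with $I\subset[k]$, $J\subset[l]$ and dimension at most $6g-3+2k+2l$. On each $\oM_T$ we put
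$$
\mbL:=\bigoplus_{j\in J}\mbL_j^{\oplus d_j},\qquad W:=\mbR^I\oplus\mbE_\mbR\oplus\mbL.
$$

Normalize all boundary nodes of a graded surface. Forget the illegal half-nodes and regard the legal ones as marked points. The connected components of the result, stabilized when possible, are called the \emph{pieces} of the surface. Stabilization turns a disk whose only special point is an internal node into a contracted boundary. By~\eqref{eq:parity}, there are three kinds of unstable pieces:
\begin{itemize}
\item a \emph{ghost}, which is a disk with one legal point;
\item an \emph{annulus}, which is a possibly nodal surface of genus $1$ without marked points;
\item a \emph{Ramond disk}, which is a disk with one Ramond point.
\end{itemize}
On a Ramond disk $|z|\le 1$ the lifting is given by a section $e_\d$ with $e_\d^2=\frac{dz}{2\pi iz}$, and the framing at the center is $\pm ie_\d$. We call the disk \emph{positive} or \emph{negative} according to this sign. An irreducible component of a surface is \emph{inessential} if it lies in an unstable piece or is contracted by the stabilization.

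The direct sum of the fibers of $W$ at the pieces of $\Sigma$ is a subspace of the fiber at $\Sigma$. It consists of the vectors whose Hodge component has no poles at the boundary nodes.

As in~\cite{PST24}, we have to work with multisections. In an orbifold chart a multisection is a finite collection of branches with positive rational weights of sum $1$. We take the branches to be Lipschitz. The branches of a sum or of a direct sum are indexed by tuples of branches of the summands. A multisection vanishes at a point if one of its branches does.

\begin{definition}
A family $\bs$ of multisections of $W$, one for each type, is \emph{coherent} if, branch by branch,
$$
\bs(\Sigma)=\bigoplus_{P\text{ a piece of }\Sigma}\bs(P).
$$
Here $\bs(P)$ is zero for ghosts and annuli, and depends only on the sign for Ramond disks.
\end{definition}

The same definition applies to the summands of $W$ and to $\Hom(\mbR^N,W)$. A \emph{density} is a continuous nonnegative section of $|\omega(\sum w_a)|$ on the universal surface, smooth over $\oM'_T$. A family of densities is coherent if on every stable piece it is the pull-back, under stabilization, of the density of this piece.

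\begin{lemma}\label{lemma:data}
There exist the following coherent families.
\begin{itemize}
\item[1.] Multisections $\Lambda$ of $\Hom(\mbR^N,W)$, for some $N$, that vanish on unstable pieces and whose branches are all surjective over $\oM'_T$.
\item[2.] Sections $\delta=(\delta_a)$ of $\mbR^I$, with $\delta_a>0$ on $\oM'_T$, equal to $1$ on positive and to $0$ on negative Ramond disks.
\item[3.] Densities $\rho$, positive over $\oM'_T$, equal to $0$ on ghosts and annuli and to $|dz/z|$ on Ramond disks, such that $|\alpha|\le\rho$ for the Hodge component $\alpha$ of every branch of $\Lambda c$ with $|c|\le 1$.
\item[4.] Densities $m$ that do not vanish identically on any closed component, and whose support avoids the boundary, the nodes, the framed points and the inessential components.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $\dim\oM_T$, as in the construction of canonical multisections in~\cite{PST24,Tes23}. The pieces of a surface with boundary nodes have types of smaller dimension, so the data over $\oM_T\setminus\oM'_T$ are prescribed.

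Consider a closed face given by one boundary node. Normalize this node and forget its illegal half-node. This does not change the collection of pieces, except that a ghost may disappear. Hence on this face the prescribed data are pulled back from smaller moduli spaces, with the standard values on unstable parts. At a corner, the branches on all adjacent faces are indexed by the same tuples of branches on the pieces, and they agree. So the prescribed data are continuous, and the prescribed branches are Lipschitz. We extend multisections by pulling them back to a collar and cutting off. We extend densities by Tietze's theorem and smoothing.

The remaining conditions are achieved by changes over $\oM'_T$. For $\Lambda$, we add finitely many new columns, equal to zero for the types already treated. They are given by local frames of $W$ and their translates under the isotropy groups, multiplied by cut-off functions that vanish outside $\oM'_T$. For $\delta$ and $\rho$, we add a positive term that tends to zero outside $\oM'_T$. For $m$, note that an inessential component degenerates only into inessential ones. So the set that the support has to avoid is closed, and we cut $m$ off near it. The surfaces with a closed component on which $m\equiv 0$ then form a compact subset of $\oM'_T$, and we add finitely many bump functions.
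\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of the open Hodge integrals in all genera}

In Section~\ref{subsection:spaces} we introduce the two moduli spaces that we need. In Section~\ref{subsection:periods} we study how the number of zeros of a coherent family changes in a homotopy. The integrals are defined in Section~\ref{subsection:definition}.

\subsection{Surfaces with one boundary component}\label{subsection:spaces}

Consider graded surfaces of genus $G=2g$ with $J=[l]$ whose smoothings have one boundary component, and therefore $g$ handles. Denote by
\begin{itemize}
\item $M=\oM_{2g,k,l,1}$ the moduli space of such surfaces with $k$ ordered boundary points and $I=\emptyset$;
\item $X$ the moduli space of such surfaces with no boundary points and $I=[k]$;
\item $Y\subset X$ the face where the boundary is contracted.
\end{itemize}
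The face $Y$ is a closed orbifold, disjoint from the other faces of $X$. There is no such face in $M$. By~\eqref{eq:dimension}, on both $M$ and $X$ the rank of $W$ equals the dimension.

Let us orient $TM\oplus\mbE_\mbR$. For $g=0$ we take the orientation of~\cite{PST24}, which is invariant under permutations of the boundary points. Let $g\ge 1$. The mapping class group is generated by Dehn twists, and these preserve the orientations of the Teichm\"uller space and of $H^1(\Sigma,\mbR)$. So the bundle is orientable. The components of $M$ are indexed by the cyclic order of the boundary points and the parity of the spin structure. Each of them contains exactly one component of the \emph{tail locus}, where a smooth disk carrying all marked points is attached by an internal node to a smooth closed spin curve $(C,S)$ of genus $g$. There $\mbE_\mbR=H^0(C,\omega_C)$, and the normal bundle is complex. We take the orientation of $\oM_{0,k,l+1,1}$, times the complex orientations, times $(-1)^{h^0(C,S)}$. This sign is the usual weight of a spin structure in the open theory, cf.~\cite{DW18}.

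\subsection{Period families}\label{subsection:periods}

Let $\Sigma^\circ$ be the complement in $\Sigma$ of the nodes and the contracted boundaries.

\begin{definition}
A \emph{period family} $\Theta$ assigns to each graded surface a multivalued element of $\mbR^I\oplus H^1(\Sigma^\circ,\mbR)\oplus\mbL$, with the following properties.
\begin{itemize}
\item[(i)] It is coherent, and it is nonzero on Ramond disks.
\item[(ii)] Its branches are continuous. For the middle component this means that the period over a cycle in $\Sigma^\circ$, transported to nearby surfaces, is continuous.
\item[(iii)] Its branches are locally Lipschitz on each stratum of each $\oM'_T$.
\end{itemize}
\end{definition}

For example, a coherent multisection $(v,\alpha,\eta)$ of $W$ that is nonzero on Ramond disks gives the period family $(v,[\Re\alpha],\eta)$. We denote it by the same letter. The zero set of a period family is closed. Over smooth surfaces a period family is a multisection of $W$. If all its zeros in $M$ or $X$ are smooth surfaces, we denote by $\#\Theta$ their algebraic number, that is, the Euler number localized at this compact set. On $X$ we use for the moment any orientation of $TX\oplus W$.

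\begin{lemma}\label{lemma:homotopy}
Let $\Theta_t$, $0\le t\le 1$, be period families that depend polynomially on $t$. For almost all $c\in\mbR^N$ the following statements hold on $M$ and on $X$.
\begin{itemize}
\item[1.] The families $\Theta_0+\Lambda c$ and $\Theta_1+\Lambda c$ vanish only at smooth surfaces.
\item[2.] On $M$ we have $\#(\Theta_1+\Lambda c)=\#(\Theta_0+\Lambda c)$.
\item[3.] On $X$ the difference $\#(\Theta_1+\Lambda c)-\#(\Theta_0+\Lambda c)$ is the number of zeros of $\Theta_t+\Lambda c$ on $Y\times[0,1]$, with the orientation induced from $X$. All these zeros lie over smooth curves.
\end{itemize}
\end{lemma}
\begin{proof}
Define the \emph{excess} of a piece by
$$
\ex:=\rk W-(3G-3+k'+2|I|+2|J|).
$$
By~\eqref{eq:parity}, $\ex\equiv G\pmod 2$. A ghost has excess $2$ and an annulus has excess $1$.

Consider a stratum of $\oM'_T$ with $j_1$ internal nodes and $j_2$ contracted boundaries. Suppose $\alpha\in\mbE_\mbR$ and $\Re\alpha$ is exact on $\Sigma^\circ$. Then $\alpha$ has real residues at the internal nodes and zero residues at the contracted boundaries. It is determined by these residues, since a harmonic function with Neumann boundary conditions is constant. So, after passing to periods, $\Lambda$ has rank at least $\rk W-j_1$, while the stratum has codimension $2j_1+j_2$. Locally, the solutions of $\Theta_t+\Lambda c=0$ lie in a Lipschitz graph of codimension $\rk W-j_1$. Its projection to $\mbR^N$ has measure zero if its dimension is less than $N$. Hence, for almost all $c$, a zero on a stable piece requires
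\begin{gather}\label{eq:generic}
\ex+j_1+j_2\le 1,\qquad\text{and}\qquad\ex+j_1+j_2\le 0\ \text{ if }t\in\{0,1\}.
\end{gather}
We may also assume that there are no zeros at surfaces of $M$ or $X$ whose only singularity is a separating internal node. Indeed, no residue is possible at such a node, so the rank does not drop.

Now let $\Sigma$ be a zero in $M$ or $X$. Then every piece is a zero, so there are no Ramond disks. Suppose that $\Sigma$ has $n$ boundary nodes and $p$ pieces, of which $p_0$ are ghosts and $p_1$ are annuli. Let $j$ be the sum of $j_1+j_2$ over the stable pieces. Passing to the pieces lowers the total of the dimension formula by $2n$ and the total rank by $n-p+1$. A ghost has at least two illegal half-nodes, and an annulus has at least one. Therefore,
\begin{gather}\label{eq:excess}
\sum_{\text{pieces}}\ex=n+p-1,\qquad n\ge 2p_0+p_1.
\end{gather}

Let $t\in\{0,1\}$. Then~\eqref{eq:generic} and~\eqref{eq:excess} give $n+p-1+j\le 2p_0+p_1\le n$. So $p=1$, $j=0$ and $n=2p_0+p_1$. If $n>0$, the only piece is a ghost or an annulus. This is impossible, because such a piece has fewer legal than illegal half-nodes. Part 1 is proved.

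For arbitrary $t$ we get $n+j\le p_0+1$. If $n=0$, then $\Sigma$ is a smooth surface, or a smooth curve in $Y$, or has a single nonseparating internal node. If $n>0$, then $(n,p_0)$ is $(1,0)$ or $(2,1)$, $j=0$, and all pieces other than ghosts have excess $1$, hence odd genus. A piece attached by a single half-node has one boundary component and even genus. So every piece has at least two half-nodes. It follows that $\Sigma$ is a component glued to itself, or a component glued twice to a ghost.

Let $\Delta$ be the locus of surfaces with an internal or a boundary node. Let $\Delta_1\subset\Delta\setminus Y$ be the subset where the dual graph is a single cycle. It is open in $\Delta$. We have shown that the zeros over $\Delta$ form a compact set $K\subset\Delta_1\times(0,1)$.

Choose a function $f\ge 0$ that vanishes exactly on $\Delta$ and is smooth elsewhere, and a small regular value $\kappa$. The total number of zeros on the boundary of $\{f\ge\kappa\}\times[0,1]$ is zero. So for parts 2 and 3 it remains to show that $\{f=\kappa\}\times[0,1]$ contributes nothing.

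Take a small compact neighbourhood $\mcN$ of the projection of $K$, with $\mcN\cap\Delta\subset\Delta_1$. Over $\mcN\setminus\Delta$ the first cohomology of the dual graph defines a real line subbundle $\ell\subset H^1(\Sigma,\mbR)$. It consists of the classes with zero periods over the cycles that avoid the nodes. For small $\kappa$, all zeros over $\{f=\kappa\}$ lie over $\mcN$. Moreover, over $\mcN\cap\{f=\kappa\}$ the zeros of the reduction of $\Theta_t+\Lambda c$ modulo $\ell$ stay away from the frontier of $\mcN$ and from $t=0,1$, since their limits as $\kappa\to 0$ belong to $K$. Hence the contribution is the integral of the product of $e(\ell)$ with a compactly supported Euler class of $W/\ell$. The Euler class of a real line bundle is torsion, so the contribution vanishes.
\end{proof}

\begin{remark}\label{remark:collar}
We will apply the lemma to the space $\hX:=X\cup(Y\times[0,1])$, glued along $Y\times\{0\}$. The bundle $W$ and the family $\Lambda$ are pulled back to the collar, and $\Theta_t$ may depend polynomially on the collar coordinate. Points of the collar over smooth curves are regarded as smooth, and $Y\times\{1\}$ plays the role of $Y$. The proof is the same, with $j_2=0$ inside the collar and $j_2=1$ at its two ends.
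\end{remark}

\subsection{Definition of the integrals}\label{subsection:definition}

\begin{theorem}\label{theorem:definition}
There exists a coherent multisection $\bs$ of $\mbE_\mbR\oplus\mbL$ that does not vanish on $\d M$. The relative Euler number
\begin{gather}\label{eq:definition}
\int_{\oM_{2g,k,l,1}}\lambda_{2g}\prod_{j=1}^l\psi_j^{d_j}:=\int_M e\left(\mbE_\mbR\oplus\mbL,\bs|_{\d M}\right)\in\mbQ
\end{gather}
does not depend on the choice of such a multisection.
\end{theorem}
\begin{proof}
Only types with $I=\emptyset$ are involved here. By part 1 of Lemma~\ref{lemma:homotopy}, we can take $\bs=\Lambda c$ for generic $c$. Given two choices $\bs_0$ and $\bs_1$, apply the lemma to $(1-t)\bs_0+t\bs_1$. For small generic $c$, the two relative Euler numbers are $\#(\bs_0+\Lambda c)$ and $\#(\bs_1+\Lambda c)$, and these are equal.
\end{proof}

For $g=0$ the Hodge bundle is zero, and~\eqref{eq:definition} is the integral of~\cite{PST24}. If~\eqref{eq:dimension} fails, we define the integral to be zero.

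%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Open Hodge integrals and the extended $2$-spin theory}\label{section:correspondence}

We recall the extended $2$-spin classes in Section~\ref{subsection:extended}, state the correspondence in Section~\ref{subsection:main} and prove it in Section~\ref{subsection:proof}.

\subsection{Extended $2$-spin classes}\label{subsection:extended}

Let $\oM^{\,2}$ be the moduli stack of closed stable curves of genus $g$ with marked points $w_0,\ldots,w_k,z_1,\ldots,z_l$ and a square root of $\omega(-\sum_{a=0}^k w_a)$. Denote by $\pi$ the universal curve, by $\mcL$ the universal root, by $\mbE$ the complex Hodge bundle and by $p$ the projection to $\oM_{g,k+l+1}$. For a complex bundle $V$ put $e_x(V):=\sum_jc_j(V)x^{\rk V-j}$, and extend this multiplicatively to $K$-theory. Then the extended $2$-spin class of~\cite{BR21} is
\begin{gather}\label{eq:extended class}
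c^{2,\ext}_{g,k+l+1}(e^2\otimes e_1^{\otimes l}\otimes e_2^{\otimes k})=(-1)^{\frac{k-1}{2}}\,2^{1-g}\left.p_*\left(x^{-1}e_x(-R^\bullet\pi_*\mcL)\,e_{2x}(\mbE)\right)\right|_{x=0}.
\end{gather}
Indeed, it is defined in~\cite[Section~3.4]{BR21} as the value of $\tau^{-1}C^{2;\sigma,\tau}_{g,k+l+1}$ at $\sigma=\tau=0$. At $\sigma=0$, a Chern root $y$ of $-R^\bullet\pi_*\mcL$ contributes the factor $\tau-y$ to $C^{2;\sigma,\tau}_{g,k+l+1}$, and a Chern root $y$ of $\mbE$ contributes $y-2\tau$. The rank of $-R^\bullet\pi_*\mcL$ is $\frac{k+1}{2}$, so the substitution $x=-\tau$ gives~\eqref{eq:extended class}.

\subsection{Main result}\label{subsection:main}

On both sides of the next formula $\psi_j$ is attached to the point $z_j$.

\begin{theorem}\label{theorem:main}
For all $g\ge 0$ we have
\begin{gather}\label{eq:main}
\int_{\oM_{2g,k,l,1}}\lambda_{2g}\prod_{j=1}^l\psi_j^{d_j}=2^g(-4)^{\frac{k-1}{2}}\int_{\oM_{g,k+l+1}}c^{2,\ext}_{g,k+l+1}(e^2\otimes e_1^{\otimes l}\otimes e_2^{\otimes k})\prod_{j=1}^l\psi_j^{d_j}.
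\end{gather}
\end{theorem}

Both integrals vanish if~\eqref{eq:dimension} fails. So Theorems~\ref{theorem:definition} and~\ref{theorem:main} prove~\cite[Conjecture~6.1]{BR21} and determine the constants left open there. The case $g=0$ is the correspondence of~\cite{BCT19,BCT24}, in the form stated in~\cite[Section~6]{BR21}. We use it only at the very end, to fix a sign.

\subsection{Proof of the main result}\label{subsection:proof}

The proof compares two period families on $\hX$. In Step 1 we construct a family $\Theta_1$ whose zeros compute the left-hand side of~\eqref{eq:main}. In Step 2 we construct a family $\Theta_0$ from a boundary value problem for spinors. In Step 3 we find the right-hand side of~\eqref{eq:main} on the face $Y$. In Step 4 we show that $\Theta_0$ has no zeros after perturbation. In Step 5 we apply Lemma~\ref{lemma:homotopy} and compare the orientations.

\subsubsection{Step 1: from Ramond points to boundary points}

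Take a surface in $M$ and, for each $a$, attach at its $a$-th boundary point a negative Ramond disk containing $w_a$. This identifies $M$ with a corner of $X$ of codimension $k$. The identification respects $\mbE_\mbR$ and $\mbL$, and the smoothing parameters $q_1,\ldots,q_k\ge 0$ identify the normal bundle with $\mbR^k$. Thus, an orientation of $TX\oplus W$ induces an orientation of $TM\oplus\mbE_\mbR$.

Let $\bs=(\alpha,\eta)$ be a coherent multisection of $\mbE_\mbR\oplus\mbL$, defined for all types, that does not vanish on $\d M$. For example, we can take the corresponding components of $\Lambda c$ for generic $c$. For a large number $R$, put
$$
h_a:=\min(1,R\delta_a-1),\qquad\Theta_1:=(h,\alpha,\eta).
$$
This family is coherent. On a Ramond disk $h_a$ equals the sign of the disk. On $Y$ we have $h=\one:=(1,\ldots,1)$. We extend $\Theta_1$ to the collar by pull-back.

\begin{lemma}\label{lemma:open count}
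For large $R$ and small generic $c$, the number $\#(\Theta_1+\Lambda c)$ on $\hX$ equals the integral~\eqref{eq:definition}, taken with the orientation induced from $X$.
\end{lemma}
\begin{proof}
As $R\to\infty$, the zeros of the multisection $\Theta_1$ accumulate at surfaces where $\bs$ and all $\delta_a$ vanish. In such a surface every $w_a$ lies on a negative Ramond disk. If this disk has one node, delete it. Otherwise, replace it by a ghost with the same nodes and one marked point. We get a point of $M$ with the same stable pieces, hence a zero of $\bs$. It does not lie in $\d M$. So all the Ramond disks had one node, and the original surface lies in the corner $M\setminus\d M$.

Choose a compact neighbourhood $M_0\subset M\setminus\d M$ of the zeros of $\bs$. Choose a product neighbourhood $M_0\times[0,q]^k\subset X$ so thin that $\bs$ does not vanish on $\d M_0\times[0,q]^k$. For large $R$ it contains all zeros of $\Theta_1$, and we have $h_a=-1$ for $q_a=0$ and $h_a=1$ for $q_a=q$. So on this neighbourhood $\Theta_1$ is homotopic, without zeros on the boundary, to the product of $\bs|_{M_0}$ and the map $(2q_a/q-1)_{a\in[k]}$, which has degree one.
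\end{proof}

\subsubsection{Step 2: a boundary value problem for spinors}

Write a section of $S$ locally as $\xi=f\sqrt{dz}$, and use the same letter for the density $m$ and for its coefficient in front of $|dz|$. The formula
$$
D\xi:=\left(\d_{\bar z}f-im\bar f\right)\sqrt{dz}\,d\bar z
$$
does not depend on the coordinate and defines a real linear operator. If $D\xi=0$, then
\begin{gather}\label{eq:d of square}
d(\xi^2)=-4m|f|^2dx\wedge dy,\qquad z=x+iy.
\end{gather}
In particular, the form $\Im\xi^2$ is closed.

Consider the following problem on a graded surface:
\begin{gather}\label{eq:problem}
D\xi=0,\qquad\Im\xi=\sqrt\rho\ \text{ on the boundary},\qquad\Im\xi(w_a)=0\ \text{ for }a\in I.
\end{gather}
The middle condition means that $\Im f=\sqrt{\rho/|e^2|}$ if $\xi=fe$, where $e$ is a real frame giving the lifting. It is also imposed at each contracted boundary, with $e$ the framing. The boundary values are required to be square integrable. Put $v_a:=\xi(w_a)\in\mbR$.

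\begin{lemma}\label{lemma:spinor}
Problem~\eqref{eq:problem} has a unique solution on every graded surface, and
$$
\Theta_0:=\left(v,[\Im\xi^2],0\right)
$$
is a period family. On a Ramond disk, $v_a$ has the sign of the disk.
\end{lemma}
\begin{proof}
Since boundary nodes are Neveu-Schwarz, the problem splits along them. By the Riemann-Roch formula on the double, the operator with real boundary conditions has index $|I|$. So our problem has index $0$. For a solution of the homogeneous problem, formula~\eqref{eq:d of square} and Stokes' theorem give
\begin{gather}\label{eq:energy}
\int_{\d\Sigma}\xi^2+\sum_{w\text{ framed}}\xi(w)^2+4\int_\Sigma m|f|^2dx\,dy=0,
\end{gather}
because the residues at internal nodes cancel. All terms are nonnegative. So $\xi$ vanishes on the boundary and on an open subset of each closed component. By unique continuation, $\xi=0$. This proves existence and uniqueness.

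On ghosts and annuli $\xi=0$. On a Ramond disk $\xi$ is a positive multiple of $ie_\d$. On a disk contracted by stabilization, $m=0$ and $\rho$ is rotation invariant. So $\xi$ is a constant multiple of $e_\d$ there, and the disk imposes exactly the condition of a contracted boundary. The period of $\Im\xi^2$ around $w_a$ is $\pm\Im v_a^2=0$. Hence $\Theta_0$ is well defined and coherent.

Let us prove continuity along a sequence $\Sigma_n\to\Sigma$. Take a form $\nu\sqrt{dz}\,d\bar z$ supported away from the boundary, the nodes and the framed points. Let $\xi'_n$ be the solution of $D\xi'_n=\nu\sqrt{dz}\,d\bar z$ on $\Sigma_n$ with the homogeneous conditions. By reflection it extends to the double, and it is holomorphic near the nodes. On a neck $z_+z_-=q$ write $(\xi'_n)^2=H\,dz_+/z_+$. Then $|H|$ is bounded by its maximum on the two ends. At a Neveu-Schwarz node the expansion of $\sqrt H$ has half-integer exponents, and this improves the bound by a factor $O(|z_+|+|z_-|)$.

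By these bounds and the elliptic estimates, a uniformly bounded sequence $\xi'_n$ has a subsequence converging to a solution on $\Sigma$. An unbounded sequence would give, after normalization, a nonzero solution of the homogeneous problem. Hence $\xi'_n$ converges to the solution $\xi'$ on $\Sigma$. The same argument bounds $\xi_n'$ uniformly by the $L^4$-norm of $\nu$, for a fixed support. Stokes' theorem gives
\begin{gather}\label{eq:Green}
2\Re\int_{\Sigma_n}f_n\nu\,dx\,dy=\int_{\d\Sigma_n}\sqrt\rho\;\xi'_n,
\end{gather}
where $\sqrt\rho$ is signed by the lifting and a contracted boundary contributes the product of the two values. The right-hand side converges, since by the improved bound the integrand is uniformly integrable near boundary nodes. So $\xi_n\to\xi$ weakly. By elliptic regularity the convergence is locally uniform away from the boundary and the nodes, and by Cauchy's formula this includes the points $w_a$. This proves property (ii).

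Along a stratum of $\oM'_T$ the family of marked surfaces is locally trivial and all coefficients vary smoothly. So property (iii) follows from~\eqref{eq:Green} and the invertibility of the operator.
\end{proof}

\subsubsection{Step 3: contribution of the contracted boundary}

A point of $Y$ is a closed spin curve $(C,S)$ with framed points $w_0,\ldots,w_k$, where $w_0$ is the contracted boundary. Putting $\mcL=S(-\sum_{a=0}^k w_a)$, we see that $Y$ covers $\oM^{\,2}$ with degree $2^{k+1}$. Over $Y$ we have $\mbE_\mbR=\mbE$. Since $Y$ is disjoint from the other faces, we may assume that $m$ and $\rho$ over $Y$ do not depend on the framing at $w_0$.

Let $P$ be the orthogonal projection of $(1,0)$-forms on $C$ to $\mbE$ with respect to the Hermitian form $i\int_C\frac{m}{\rho}\,\theta\wedge\overline{\theta'}$. This form is positive definite on $\mbE$. Consider the section
$$
\Xi_t:=\left((1-t)v+t\one,\ (1-t)^2P(\xi^2),\ 0\right)
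$$
of $\mbR^k\oplus\mbE\oplus\mbL$ over $Y\times[0,1]$.

The solutions of $D\zeta=0$ with $\zeta(w_1),\ldots,\zeta(w_k)\in\mbR$ form a real line bundle $\mcK$ over $Y$, spanned by $\xi$. We identify $Y\times(0,1)$ with its positive half by $\zeta=\frac{1-t}{t}\xi$. The index bundle of the operator
\begin{gather}\label{eq:operator}
\zeta\mapsto\left(D\zeta,\zeta(w_1),\ldots,\zeta(w_k)\right)
\end{gather}
is $\mcK-\mbR^k$, and it is oriented by deforming $D$ to $\bar\d$. Together with the complex orientations of $Y$, $\mbE$ and $\mbL$, this fixes the signs of the zeros of $\Xi_t$.

\begin{proposition}\label{proposition:closed count}
Suppose that $m$ is multiplied by a sufficiently small positive constant. Then $\Xi_0$ and $\Xi_1$ vanish nowhere, and the relative Euler number of $\Xi_t$ equals the right-hand side of~\eqref{eq:main}.
\end{proposition}
\begin{proof}
Choose a complex vector bundle $B$ over $Y$ with a linear map to $S$-valued $(0,1)$-forms, supported away from the special points, that surjects onto every $H^1(C,S)$. For small $u\ge 0$ the spaces
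$$
A_u:=\{(\zeta,b)\mid b\in B,\ \bar\d\zeta-ium\bar\zeta=b\}
$$
form a continuous family of vector bundles over $Y$, by the estimates of Step 2. The bundle $A_0$ is complex, and $A_0-B=R^\bullet\pi_*S$. Define
$$
\Phi_u\colon A_u\to B\oplus\mbC^k\oplus\mbE,\qquad\Phi_u(\zeta,b):=\left(b,\zeta(w_1),\ldots,\zeta(w_k),P(\zeta^2)\right).
$$
Suppose that $\Phi_0(\zeta,b)=0$. Then $\zeta$ is holomorphic, and $\zeta(w_0)=0$ by the residue theorem. So $\zeta^2=P(\zeta^2)=0$. By compactness and homogeneity, for all small $u$ the map $\Phi_u$ vanishes only on the zero section, and these maps form a proper homotopy. We rescale $m$ so that this holds for $0\le u\le 1$. Then $\Xi_0$ vanishes nowhere. For $\Xi_1$ this is obvious.

Let $\gamma\in H^*(Y,\mbQ)$ be the fiber integral of the pull-back of the Thom class under $\Phi_0$. The map $\Phi_0$ is equivariant for the circle action with weight $2$ on $\mbE$ and weight $1$ on the other bundles. Hence $\gamma$ is the value at $x=0$ of an equivariant class $\gamma(x)\in H^*(Y,\mbQ)[x]$. Restriction to the zero section gives
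$$
\gamma(x)\,e_x(A_0)=e_x(B)\,x^k\,e_{2x}(\mbE).
$$
The framings give $R^\bullet\pi_*S=R^\bullet\pi_*\mcL+\mbC^{k+1}$. Therefore,
\begin{gather}\label{eq:gamma}
\gamma(x)=x^{-1}e_x(-R^\bullet\pi_*\mcL)\,e_{2x}(\mbE).
\end{gather}

On the other hand, $\int_Y\gamma\prod\psi_j^{d_j}$ is the number of zeros on the total space of $A_1$ of the map $\Phi_1+(0,\one,0)$, taken together with the zero section of $\mbL$. The linear equations $b=0$ and $\Im\zeta(w_a)=0$, $a\in[k]$, cut out $\mcK$ transversally. On $\mcK$ there remains the section
$$
\left((\zeta(w_a)+1)_{a\in[k]},\ P(\zeta^2),\ 0\right),
$$
which does not vanish at $\zeta=0$. Changing the framing at $w_0$ preserves this section and the orientations, and interchanges the two halves of $\mcK$. On the positive half the section is $\Xi_t$, up to a positive rescaling of its components. So the relative Euler number of $\Xi_t$ is
$$
\frac12\int_Y\gamma\prod_{j=1}^l\psi_j^{d_j}=2^k\int_{\oM^{\,2}}\gamma(0)\prod_{j=1}^l\psi_j^{d_j}.
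$$
It remains to compare~\eqref{eq:gamma} with~\eqref{eq:extended class}.
\end{proof}

We extend $\Theta_0$ to the collar $Y\times[0,1]$, with coordinate $r$, by
$$
\Theta_0:=\left(v,\left[\Im\left((1-r)\xi^2+rP(\xi^2)\right)\right],0\right).
$$

\subsubsection{Step 4: the minimum principle}

\begin{proposition}\label{proposition:no zeros}
Suppose that $m$ is multiplied by a sufficiently small positive constant. Then, for all sufficiently small $c$, the family $\Theta_0+\Lambda c$ has no zeros at smooth points of $\hX$.
\end{proposition}
\begin{proof}
We first treat $X\setminus Y$, for any fixed $m$. Suppose that $c_n\to 0$, $|c_n|\le 1$, and that a branch of $\Theta_0+\Lambda c_n$ vanishes at a smooth surface $\Sigma_n$. Let $\alpha_n$ be the Hodge component of this branch of $\Lambda c_n$. Then $v(\Sigma_n)\to 0$ and
$$
\Im(\xi_n^2+i\alpha_n)=d\varphi_n
$$
for a function $\varphi_n$ on $\Sigma_n\setminus\{w_1,\ldots,w_k\}$. This function is harmonic outside $\supp m$.

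We claim that $\varphi_n$ has no local minimum on $\d\Sigma_n$. Near a boundary point, identify $\Sigma_n$ with the upper half-plane so that $\sqrt{dz}$ gives the lifting. On the real axis write $\xi_n=(b+i\mu)\sqrt{dz}$ and $\alpha_n=a\,dz$, with $a,b,\mu$ real. Then $\mu>0$, and $|a|\le\mu^2$ by the choice of $\rho$. We have
$$
\d_x\varphi_n=2b\mu+a,\qquad\d_y\varphi_n=b^2-\mu^2.
$$
If the first expression vanishes, then $|b|\le\mu/2$, and the second one is negative. The claim follows.

Pass to a subsequence with $\Sigma_n\to\Sigma$ in $X$. The solution $\xi$ on $\Sigma$ has $v=0$. Call a component of $\Sigma$ \emph{active} if $\xi\not\equiv 0$ on it. A component with a boundary circle or a contracted boundary is active unless it is a ghost or lies in an annulus, since $\rho\ne 0$ there. Choose small disjoint disks, away from $\supp m$, around the points $w_a$ and around both branches of every internal node that does not lie in an annulus. Remove from $\Sigma$ these disks and the inactive closed components. Let $U_n\subset\Sigma_n$ be the compact subsurface corresponding to what remains. Its boundary consists of $\d\Sigma_n$ and of circles that converge to circles on active components.

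The minimum of $\varphi_n$ on $U_n$ is not attained on $\d\Sigma_n$. By the minimum principle for harmonic functions, it is attained at a point $y_n$ that lies in $\supp m$ or on one of the circles. The support of $m$ avoids the boundary, the nodes and the inessential components. So, along a subsequence, $y_n$ converges to a smooth interior point $y$ of an active component. On this component the functions $\varphi_n-\varphi_n(y_n)$ converge to a primitive $\varphi$ of $\Im\xi^2$. It satisfies $\varphi(y)=0$, and $\varphi\ge 0$ outside the removed disks.

Let us show that $y$ is a local minimum of $\varphi$. This is clear unless $y$ lies on the boundary of a removed disk. In this disk $\varphi$ is harmonic, apart from a possible logarithmic singularity at a Ramond node. If there is no singularity, or if $\varphi\to+\infty$ at the node, then $\varphi\ge 0$ in the disk, as required. Suppose that $\varphi\to-\infty$. Then $\xi\ne 0$ at the node. So the opposite branch is active too, and its circle belongs to $U_n$. Along the neck, the mean value of $\varphi_n$ over a circle is a linear function of the logarithm of the radius. Its slope stays away from zero, while the length of the neck tends to infinity. Hence the mean value of $\varphi_n-\varphi_n(y_n)$ over the opposite circle tends to $-\infty$. This contradicts the choice of $y_n$.

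Now $|\nabla\varphi|=|f|^2$, and~\eqref{eq:d of square} gives
$$
\d_x^2\varphi+\d_y^2\varphi=4m|\nabla\varphi|.
$$
This can be read as a linear elliptic equation with bounded coefficients and no term of order zero. By the strong minimum principle, $\varphi$ is constant near $y$. By unique continuation $\xi$ vanishes on an active component, which is a contradiction.

Consider now the collar. If the statement fails, there are zeros over smooth curves $C_n$, for densities $u_nm$ and parameters $c_n$ with $u_n\to 0$ and $c_n\to 0$. The norms of the vectors $(\xi_n,0)\in A_{u_n}$ are bounded from below, because $\Im\xi_n(w_0)$ is prescribed. Divide $\xi_n$ by its norm and pass to a limit. We obtain a holomorphic section $\xi\ne 0$ on a stable curve, with $\xi(w_1)=\ldots=\xi(w_k)=0$. Then $\xi(w_0)=0$ and $P(\xi^2)=\xi^2$. So $\Im\xi^2$ is again a limit of exact forms $d\varphi_n$ that are harmonic on the necks. Remove the inactive components and small disks around all nodes and framed points. The minimum points of $\varphi_n$ on what remains accumulate on an active component, and the last two paragraphs give a contradiction.
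\end{proof}

\subsubsection{Step 5: proof of Theorem~\ref{theorem:main}}

Fix $m$ so that Propositions~\ref{proposition:closed count} and~\ref{proposition:no zeros} hold. The locus of smooth surfaces in $X$ and the locus of smooth curves in $Y$ are both quotients of unions of contractible Teichm\"uller spaces, with the same indexing set and the same group. So the orientation of Step 3 extends uniquely to an orientation of $TX\oplus W$.

Join $\Theta_0$ to $\Theta_1$ by a homotopy $\Theta_t$, taking the coefficients $1-t$ and $t$ in the components $\mbR^I$ and $\mbL$, and the coefficients $(1-t)^2$ and $t^2$ in the middle component. The two families have the same sign on Ramond disks, so every $\Theta_t$ is a period family. On $Y\times\{1\}$, under the map $\theta\mapsto[\Im\theta]$ on $\mbE$, the homotopy comes from the multisection $\Xi_t+(0,it^2\alpha,t\eta)$. Scaling $\alpha$ and $\eta$ to zero creates no zeros at $t=0,1$. So this multisection has the same relative Euler number as $\Xi_t$.

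Apply Lemma~\ref{lemma:homotopy} and Remark~\ref{remark:collar} with a small generic $c$. By Proposition~\ref{proposition:no zeros}, $\#(\Theta_0+\Lambda c)=0$. By Lemma~\ref{lemma:open count} and Proposition~\ref{proposition:closed count}, we obtain~\eqref{eq:main} for the orientation of $M$ induced from $X$. It remains to compare this orientation with the one of Section~\ref{subsection:spaces}.

Let $g=0$. Both orientations are invariant under permutations of the $k$ points, and these act transitively on the components of $M$. So the orientations differ by a sign $\epsilon(k,l)$, which does not depend on the $d_j$.

Let $g\ge 1$. Consider the locus in $X$ where a closed spin curve $(C,S)$ of genus $g$ is attached by an internal node to a surface of genus $0$ with all marked points. This node is Neveu-Schwarz. So, on the intersection of this locus with $Y$, the operator~\eqref{eq:operator} is the direct sum of the corresponding operator in genus $0$ and the operator $D$ on $C$. By~\eqref{eq:energy}, the second summand is invertible for every positive multiple of $m$. For small multiples its sign, relative to the complex orientation, is the sign of the antilinear isomorphism
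$$
H^0(C,S)\to H^1(C,S),\qquad\zeta\mapsto[-im\bar\zeta].
$$
This sign is $(-1)^{h^0(C,S)}$. Every component of our locus meets $Y$. Hence along the whole locus the orientation of $TX\oplus W$ is the genus $0$ orientation, times the complex orientations, times $(-1)^{h^0(C,S)}$. Restricting to the tail locus of $M$, we see that the two orientations of $M$ differ by $\epsilon(k,l+1)$.

Finally, formula~\eqref{eq:main} is known for $g=0$. Its left-hand side is nonzero for $(k,l)=(3,0)$. It is also nonzero for $l\ge 1$ and $d_2=\ldots=d_l=0$, by the explicit formula and the string equation of~\cite{PST24}. So all the signs that occur are equal to $1$, and the theorem is proved.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Open Hodge integrals and the discrete KdV equation}

In this section we compute the open Hodge integrals. With the normalization used for psi-integrals in~\cite{PST24,Tes23}, put
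\begin{align*}
\langle\tau_{d_1}\cdots\tau_{d_l}\sigma^k\lambda_{2g}\rangle&:=2^{-\frac{2g+k-1}{2}}\int_{\oM_{2g,k,l,1}}\lambda_{2g}\prod_{j=1}^l\psi_j^{d_j},\\
\mcF(t_*,s,\eps)&:=\sum_{g,k,l}\ \sum_{d_1,\ldots,d_l\ge 0}\frac{\eps^{2g}s^k}{k!\,l!}\langle\tau_{d_1}\cdots\tau_{d_l}\sigma^k\lambda_{2g}\rangle\prod_{j=1}^lt_{d_j}.
\end{align*}
We write $x=t_0$. Let $u=t_0+t_0t_1+\ldots$ be the formal solution of $u=\sum_{d\ge 0}t_du^d/d!$.

\begin{theorem}\label{theorem:discrete KdV}
The series $\mcF$ is the unique solution of
\begin{gather}\label{eq:discrete KdV}
\cos\left(\frac{\eps\d_x}{2}\right)\frac{\d\mcF}{\d s}=u+\frac{2}{\eps^2}\left(\sin\left(\frac{\eps\d_x}{2}\right)\mcF\right)^2,\qquad\mcF|_{s=0}=0.
\end{gather}
\end{theorem}
\begin{proof}
Let $F^2(t^*_*,\eps)$ be the generating series of the extended $2$-spin numbers from~\cite[Section~4.3]{BR21}. By Theorem~\ref{theorem:main}, the substitution $t^1_d=t_d$, $t^2_d=\delta_{d,0}\sqrt{-2}\,s$ turns $F^2$ into $\sqrt{-2}\,\mcF$.

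By~\cite[Theorem~4.1]{BR21}, the series $V:=\frac{2}{\eps}\sin(\eps\d_x/2)F^2$ satisfies the discrete KdV equation
$$
\frac{\d V}{\d t^2_0}=\frac{2}{\eps}\tan\left(\frac{\eps\d_x}{2}\right)\left(u-\frac{V^2}{4}\right).
$$
Their series $u$ agrees with ours, since it solves $\frac{\d u}{\d t_d}=\frac{u^d}{d!}u_x$ with initial value $x$. It is also shown in~\cite[Section~4.4.1]{BR21} that $\frac{\d F^2}{\d t^2_0}$ is a differential polynomial in $u$ and $V$ without constant term. Therefore,
$$
\cos\left(\frac{\eps\d_x}{2}\right)\frac{\d F^2}{\d t^2_0}=u-\frac{V^2}{4},
$$
and the substitution gives~\eqref{eq:discrete KdV}. The equation determines the coefficients of the powers of $s$ recursively.
\end{proof}

Define the Euler numbers by $1/\cos z=\sum_{g\ge 0}E_{2g}z^{2g}/(2g)!$.

\begin{corollary}
For $l\ge 1$ and $\sum d_j=2g+l-1$ we have
$$
\langle\tau_{d_1}\cdots\tau_{d_l}\sigma\lambda_{2g}\rangle=\binom{2g+l-1}{d_1,\ldots,d_l}\frac{E_{2g}}{4^g(2g)!}.
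$$
For $n\ge 0$ we have
$$
\sum_{g\ge 0}\eps^{2g}\langle\tau_{2g+n}\sigma^{2n+1}\lambda_{2g}\rangle=\frac{2^nn!}{\cos(\eps/2)}\left(\frac{\tan(\eps/2)}{\eps/2}\right)^n.
$$
\end{corollary}
\begin{proof}
At $s=0$ equation~\eqref{eq:discrete KdV} gives $\d_s\mcF=\cos(\eps\d_x/2)^{-1}u$. By Lagrange inversion,
$$
u=\sum_{n\ge 1}\frac{1}{n!}\sum_{d_1+\ldots+d_n=n-1}\binom{n-1}{d_1,\ldots,d_n}\prod_{j=1}^nt_{d_j},
$$
and the first formula follows.

For $t_{\ge 1}=0$ we have $u=x$ and $\mcF=xs+s^3/6$. Differentiate~\eqref{eq:discrete KdV} at this locus along $\sum_da^d\frac{\d}{\d t_d}$, where $a$ is a formal variable. The derivative of $u$ is $e^{ax}$. So the derivative of $\mcF$ is $H(s)e^{ax}$, where
$$
\cos(\eps a/2)H'(s)=1+\frac{2s}{\eps}\sin(\eps a/2)H(s),\qquad H(0)=0.
$$
Hence
$$
H(s)=\frac{1}{\cos(\eps a/2)}\sum_{n\ge 0}\frac{s^{2n+1}}{(2n+1)!!}\left(\frac{\tan(\eps a/2)}{\eps/2}\right)^n,
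$$
which gives the second formula.
\end{proof}

For example, $\langle\tau_2\sigma\lambda_2\rangle=\frac18$, $\langle\tau_3\sigma^3\lambda_2\rangle=\frac{5}{12}$ and $\langle\tau_4\sigma\lambda_4\rangle=\frac{5}{384}$.

\begin{remark}
We have treated only $r=2$. For $r\ge 3$ it is natural to replace the square of a spinor by its $r$-th power. However, Witten's equation then becomes nonlinear, and new kinds of boundary nodes appear. Whether the extended $r$-spin theory has an open counterpart in all genera remains a question.
\end{remark}

\end{document}
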